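\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}

\title{Optimal $\ell_p$ Row Sparsification for $p>2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Denote by $S_p(r,\epsilon)$ the number of reweighted rows that a matrix $A$ of rank $r$ may need in order to approximate $\|Ax\|_p^p$ for all $x$ with relative error $\epsilon$. For every fixed real $p>2$ we prove
\[
 S_p(r,\epsilon)=O_p(r^{p/2}/\epsilon^2).
\]
This was known for even $p$. For the other exponents, earlier bounds lose a logarithm of the rank or a small power of $1/\epsilon$.

We also determine exactly when this order is attained. We prove a matching lower bound for $\epsilon\ge r^{-1/2}$. At higher accuracy the count drops: for every $\zeta<p-2$, the upper bound can be divided by $\log^{\zeta}(2+1/(r\epsilon^2))$.
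\end{abstract}

\section{Introduction}

Let $p>0$ and let $A\in\R^{m\times n}$ have rows $a_i^\top$. A \emph{sparsifier} of $A$ with accuracy $\epsilon$ is a vector $w\in[0,\infty)^m$ such that
\begin{equation}\label{eq:sparsifier}
 \Big|\sum_iw_i|a_i^\top x|^p-\|Ax\|_p^p\Big|\le\epsilon\|Ax\|_p^p\qquad\text{for every }x\in\R^n .
\end{equation}
Its size is the number of nonzero weights. Following Song and Zhang~\cite{sz}, we write $S_p(r,\epsilon)$ for the supremum, over matrices of rank $r$, of the least size of a sparsifier. Throughout, $r\ge2$ and $0<\epsilon\le1/2$.

For $0<p\le2$ the bound $O_p(r/\epsilon^2)$ is known~\cite{bss,rr,sz}. Above two, $\Omega_p(r^{p/2})$ rows are necessary~\cite{bdgjn}, and the natural target is $O_p(r^{p/2}/\epsilon^2)$. Schechtman~\cite{sch} reached it for even $p$. For general $p>2$, Song and Zhang~\cite[Theorem~1.3]{sz} came within a factor $1+\Lambda/t^{p-2}$, where $\Lambda:=\log(2r)$ and $t:=\log(2\sqrt\Lambda/\epsilon)$. Pellegrino and Teixeira~\cite{pt} and Dai and Kosov~\cite{dk} then removed the logarithm of the rank at the expense of the accuracy. The better of their bounds is $O_{p,\sigma}(r^{p/2}/\epsilon^{2+\sigma})$ for every $\sigma>0$~\cite[Theorem~1]{pt}, and that paper leaves the optimal dependence on $\epsilon$ open.

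In this paper we reach the target for all $p>2$, and we find the full range of accuracies in which it is optimal.

\subsection{Our Results}

\begin{theorem}[Upper bound, informal version of Theorem~\ref{thm:upper}]\label{thm:upper_informal}
For every $p>2$, $S_p(r,\epsilon)=O_p(r^{p/2}/\epsilon^2)$. More precisely, for every $0<\zeta<p-2$,
\[
 S_p(r,\epsilon)=O_{p,\zeta}\Big(\frac{r^{p/2}}{\epsilon^2\ell^{\zeta}}\Big),\qquad
 \ell:=\log\Big(2+\frac1{r\epsilon^2}\Big).
\]
\end{theorem}

\begin{theorem}[Optimality, informal version of Theorems~\ref{thm:upper} and~\ref{thm:lower}]\label{thm:tight_informal}
For every $p>2$, uniformly for $r^{-1/2}\le\epsilon\le1/2$,
\[
 S_p(r,\epsilon)=\Theta_p(r^{p/2}/\epsilon^2).
\]
Along any sequence of pairs $(r,\epsilon)$, this is the order of $S_p(r,\epsilon)$ if and only if $\epsilon\sqrt r$ stays bounded away from zero.
\end{theorem}

After approximating a basis by simple functions, Theorem~\ref{thm:upper_informal} also embeds every $r$-dimensional subspace of real $L_p$, $p>2$, into $\ell_p^N$ with distortion $1+\epsilon$ and $N=O_p(r^{p/2}/\epsilon^2)$.

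The threshold $\epsilon\asymp r^{-1/2}$ was known for even $p$~\cite[Theorem~1.4]{sz}. Theorem~\ref{thm:tight_informal} shows that it does not come from the polynomial nature of $|t|^p$. This is in contrast with $0<p<2$, where the order $r/\epsilon^2$ persists at every polynomial accuracy~\cite[Theorem~1.2]{sz}.

We do not determine the exact saving beyond the threshold for non-even $p$. When $\epsilon\le1/r$ and $L:=\log(2/\epsilon)\le\sqrt r$, the ratio $\epsilon^2S_p/r^{p/2}$ is $\Omega_p(L^{-3(p-1)/2})$ by~\cite[Theorem~10.1(c)]{sz}, and it is $O_{p,\zeta}(L^{-\zeta})$ for every $\zeta<p-2$ by Theorem~\ref{thm:upper_informal}. Thus the saving there lies between two powers of $L$, and the exponent remains open.

\subsection{Related Work}

Table~\ref{tab:history} compares the bounds. Our proof uses several ideas from the three closest papers. The decomposition of a query into localized pieces comes from~\cite{pt,dk}. We use a sparse approximation lemma of Dai and Kosov (Lemma~\ref{lem:dk}) and their normalization of local weights. Lemma~\ref{lem:poly_energy} follows the counting argument of Pellegrino and Teixeira~\cite[Section~4]{pt}, who also use projections onto nested moment balls~\cite[Section~3]{pt}. From~\cite{sz} we take the cancellation of leading polynomial features, the use of random frames in lower bounds, and the packing of row masses. The new ingredients of the upper bound are Theorem~\ref{thm:local} and the second-order chaining of Section~\ref{sec:smooth}.

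\begin{table}[ht]
\centering\small
\begin{tabular}{@{}r l l@{}}
\toprule
Year & Reference & Row count\\
\midrule
\multicolumn{3}{@{}l}{Upper bounds}\\
1989 & \cite{blm} & $O_{p,\epsilon}(r^{p/2}\Lambda)$\\
2011 & \cite{sch} & $O_p(r^{p/2}/\epsilon^2)$, even $p$\\
2021 & \cite{kos} & $O_p(r^{p/2}\epsilon^{-2}\log(2r/\epsilon))$\\
2026 & \cite{sz} & $O_p(r^{p/2}\epsilon^{-2}(1+\Lambda/t^{p-2}))$\\
2026 & \cite{pt} & $O_{p,\sigma}(r^{p/2}/\epsilon^{2+\sigma})$\\
2026 & \cite{dk} & $O_{p,\epsilon}(r^{p/2})$\\
 & Theorem~\ref{thm:upper} & $O_{p,\zeta}(r^{p/2}\epsilon^{-2}\ell^{-\zeta})$\\
\midrule
\multicolumn{3}{@{}l}{Lower bounds}\\
1977 & \cite{bdgjn} & $\Omega_p(r^{p/2})$\\
2026 & \cite{sz} & $\Omega_p(r^{p/2}/\epsilon^2)$, even $p$ and $\epsilon\ge r^{-1/2}$\\
2026 & \cite{sz} & $\Omega_p(r^{p/2}\epsilon^{-2}L^{-O_p(1)})$, non-even $p$ and $r\ge C_pL$\\
 & Theorem~\ref{thm:lower} & $\Omega_p(r^{p/2}\min\{\epsilon^{-2},r\})$\\
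\bottomrule
\end{tabular}
\caption{Bounds on $S_p(r,\epsilon)$ for $p>2$.}\label{tab:history}
\end{table}

\subsection{Roadmap}

Section~\ref{sec:overview} describes the ideas, and Section~\ref{sec:prelim} contains definitions and standard facts. Section~\ref{sec:upper} derives the upper bound from a discrepancy theorem, which is proved in Sections~\ref{sec:local} and~\ref{sec:smooth}. Section~\ref{sec:lower} gives the lower bound. Appendix~\ref{app:dk} reproduces the proof of Lemma~\ref{lem:dk}.

\section{Technical Overview}\label{sec:overview}

In Lewis coordinates, deleting a fixed fraction of $N$ rows is a discrepancy problem for vectors $s=(\ip{u_i}{x})_i$, where $u_i$ and $x$ lie in the unit ball and $\|s\|_p^p\le M\asymp N/r^{p/2}$. We need a partial coloring $z$ with $|\sum_iz_i|s_i|^p|=O(\sqrt M)$. The proofs in~\cite{pt,dk} approximate $s$ within $h$ by localized pieces whose total description length is about $h^{-2-\sigma}\log M$. Chaining then pays $h^{-\sigma/2}\sqrt{M\log M}$ at scale $h$. We must remove the factor $\log M$ and make the sum over scales converge.

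\subsection{Description Length Independent of $M$ (Section~\ref{sec:local})}

A Schatten norm estimate gives blocks of rows, with small overlap, such that a few blocks cover nearly all large entries of any $s$. We summarize each block by $h^{-O(1)}$ probe vectors. The probes have energy $h^{-O(1)}$ in place of $M$, so approximating their values costs no factor $\log M$.

\subsection{Chaining Tangent Lines (Section~\ref{sec:smooth})}

We chain the first-order Taylor approximations of $|s|^p$. An increment has the form $\alpha+\psi s$ and norm $O(h^{1+\gamma}\sqrt M)$, where $\gamma>0$ because $p>2$. The gain $h^\gamma$ outweighs the loss $h^{-O(\sigma)}$, but the increment still depends on the exact query. We therefore split each piece of $\psi$ along the spectrum of its rows. The part with large eigenvalues has dimension $h^{-O(1)}$, so its chain stops at scale $h^{O(1)}$. The part with small eigenvalues gives one Gaussian vector per piece. We show that these vectors act on queries as if they were orthogonal.

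\subsection{The Threshold $\epsilon\asymp r^{-1/2}$ (Sections~\ref{sec:upper} and~\ref{sec:lower})}

When $M\gg r$, linear constraints on the coloring make an analytic approximation of $|t|^p$ negligible, and the discrepancy theorem is applied only to the small remainder. For the lower bound we use $r^{p/2}$ randomly rotated groups of about $\epsilon^{-2}$ rows. Each row has its own direction within its group, which is possible as long as $\epsilon^{-2}\lesssim r$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

We write $\|\cdot\|$ for the Euclidean norm, $G$ for a standard Gaussian vector, and $\gamma_H$ for the standard Gaussian measure on a subspace $H$. Products of vectors, and scalar functions applied to vectors, act entrywise. Constants $c,C$ may depend on the fixed parameters $p,\zeta,\beta,\sigma,\delta$, and on nothing else.

In Sections~\ref{sec:upper}--\ref{sec:smooth} we consider vectors $u_1,\ldots,u_N\in\R^r$ of norm at most one and a number $M\ge1$, and we define
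\begin{equation}\label{eq:T}
 s=s(x):=(\ip{u_i}{x})_{i\in[N]},\qquad T:=\{x:\|x\|\le1,\ \|s(x)\|_p^p\le M\}.
\end{equation}
The set $T$ is compact, convex and symmetric.

\subsection{Probability and Geometry}

\begin{lemma}[Gaussian estimates, see \cite{ver}]\label{lem:gauss}
Let $X$ be a centered Gaussian vector with $\E\|X\|^2\le\xi^2$ and covariance at most $\lambda I$. For $t>0$,
\[
 \Pr[\|X\|>\xi+t]\le e^{-t^2/(2\lambda)},\qquad \Pr[\|X\|>t]\le2e^{-t^2/(4\xi^2)} .
\]
If $f$ is a $\Gamma$-Lipschitz map from the unit ball of $\R^r$ to $\R^n$ with $f(0)=0$, then $\E\sup_x|\ip G{f(x)}|\le2\Gamma\sqrt r$.
\end{lemma}

\begin{lemma}[Nets for slabs \cite{hw}]\label{lem:net}
Let $y_1,\ldots,y_m$ span a space of dimension at most $d$, where $d\ge1$, and let $t>0$ and $0<\eta\le1/2$. Some subset of $[m]$ of size $O(d\eta^{-1}\log(1/\eta))$ meets every set $\{i:|\ip{y_i}x|>t\}$ that has more than $\eta m$ elements.
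\end{lemma}

\begin{lemma}[Lewis coordinates \cite{lew}]\label{lem:lewis}
If $A$ has nonzero rows and rank $r$, then in suitable coordinates $\|Ax\|_p^p$ is a constant multiple of $F(x):=\sum_i\nu_i|\ip{v_i}x|^p$, term by term. Here $\nu$ is a probability vector, the $v_i\in\R^r$ are unit vectors, and $\sum_i\nu_iv_iv_i^\top=I/r$.
\end{lemma}

\begin{lemma}[Partial coloring in a subspace \cite{rot}]\label{lem:rothvoss}
There is an absolute $\delta_R>0$ such that the following holds for large $n$. If $H\subseteq\R^n$ has codimension at most $\delta_Rn$ and $\mathcal K\subseteq H$ is closed, convex and symmetric with $\gamma_H(\mathcal K)\ge e^{-\delta_Rn}$, then some point of $\mathcal K\cap[-1,1]^n$ has $\Omega(n)$ coordinates in $\{-1,1\}$.
\end{lemma}

\begin{lemma}[Sparse approximation {\cite[Lemma~4.2]{dk}}]\label{lem:dk}
Let $p>2$, $L\ge2$, $0<h<1/8$, and let $n\ge2$ be an integer. Let $v_j$, $j\in J$, be finitely many vectors of norm at most one. There are $J\times J$ matrices $K_1,\ldots,K_n$, where $K_l$ has at most $D_l$ nonzero entries in each row and column, with the following property. For every $x$ with $\|x\|\le1$ and $\sum_j|\ip{v_j}x|^p\le L$ there are $z_1,\ldots,z_n\in\mathbb Z^J$ with
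\[
 \max_j\Big|\ip{v_j}x-\sum_l(K_lz_l)_j\Big|\le(n+3)h,\qquad
 \sum_l\|z_l\|_1\log(2+D_l)\le C_{p,n}h^{-2-2/n}\log(2L/h).
\]
\end{lemma}

\subsection{Dictionaries and Tame Families}

A \emph{dictionary} on a finite set $I$ is a finite set of \emph{atoms} $\omega$. Each atom has a \emph{region} $R_\omega\subseteq I$ and a \emph{cost} $\kappa_\omega\ge1$, and we require
\begin{equation}\label{eq:kraft}
 \sum_{\omega:\,i\in R_\omega}e^{-\kappa_\omega}\le1\qquad(i\in I).
\end{equation}
An atom may carry a vector supported in its region. A \emph{word} is a set of atoms. Its cost and its vector are the sums of those of its atoms. The disjoint union of two dictionaries is a dictionary once every cost is increased by one. We always delete atoms that occur in none of the words under consideration.

\begin{lemma}[Clustering]\label{lem:cluster}
Suppose all regions have size at most $S$, and let $0<\theta\le S$. Join two atoms if their regions share at least $\theta$ points. Give each connected set $\mathcal C$ of atoms the region $\bigcup_{\omega\in\mathcal C}R_\omega$ and the cost $\sum_{\omega\in\mathcal C}(\kappa_\omega+\log(eS/\theta))$. Then the connected sets form a dictionary.
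\end{lemma}
\begin{proof}
This is the usual tree count. Define $w_\omega:=e^{-\kappa_\omega}\theta/(eS)$. Summing Eq.~\eqref{eq:kraft} over $i\in R_\omega$ shows that the neighbors of $\omega$ have total weight at most $1/e$. Let $Z_n(\omega)$ be the sum of $\prod_{\omega'\in\mathcal C}w_{\omega'}$ over connected $\mathcal C\ni\omega$ with at most $n$ atoms. Each component of $\mathcal C\setminus\{\omega\}$ contains a neighbor of $\omega$. By induction on $n$,
\[
 Z_n(\omega)\le w_\omega\prod_{\omega'\sim\omega}(1+Z_{n-1}(\omega'))\le ew_\omega .
\]
Summing over the atoms whose region contains $i$ gives at most $\theta/S\le1$.
\end{proof}

To \emph{cluster at threshold $\theta$} is to replace each word by the set of its connected components. Atoms in different components share fewer than $\theta$ points.

A family $\mathcal F\subseteq\R^I$ is \emph{$(\delta,b)$-tame} if there is a Borel map $g\mapsto B(g)\subseteq I$ on $\R^I$ such that $\E|B(G)|\le\delta|I|$ and
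\[
 \sup_{f\in\mathcal F}|\ip{g-g'}f|\le b\qquad\text{whenever $g$ and $g'$ agree on }B(g)\cup B(g').
\]
Tameness is additive. If $\mathcal F_j$ is $(\delta_j,b_j)$-tame, then the convergent sums $\sum_jf_j$ with $f_j\in\mathcal F_j$ form a $(\sum_j\delta_j,\sum_jb_j)$-tame family, as one sees by taking the union of the sets $B_j(g)$.

\section{Row Sparsification for $p>2$}\label{sec:upper}

\subsection{Main Result}

\begin{theorem}[Upper bound above two]\label{thm:upper}
Fix $p>2$ and $0<\zeta<p-2$, and define $\ell:=\log(2+1/(r\epsilon^2))$. Every matrix of rank $r$ has a sparsifier satisfying Eq.~\eqref{eq:sparsifier} of size at most $C_{p,\zeta}\,r^{p/2}\epsilon^{-2}\ell^{-\zeta}$.
\end{theorem}
\begin{proof}
Define $M_*:=C_1\epsilon^{-2}\ell^{-\zeta}$ with $C_1\ge1$. Since $\ell^\zeta\le C(2+1/(r\epsilon^2))^{1/2}$, we have $M_*\ge cC_1$ and $\log(2+M_*/r)\ge c\ell$, with $c$ independent of $C_1$. While more than $2r^{p/2}M_*$ rows remain, apply Lemma~\ref{lem:round} and absorb the multipliers into the rows. The number of rows falls geometrically, so the relative errors sum to at most
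\[
 CM_*^{-1/2}\log^{-\zeta/2}(2+M_*/r)\le CC_1^{-1/2}\epsilon .
\]
For large $C_1$ every round is admissible and this sum is at most $\epsilon/2$. In particular the rank stays equal to $r$. The accumulated factor lies in $[1-\epsilon/2,e^{\epsilon/2}]\subseteq[1-\epsilon,1+\epsilon]$.
\end{proof}

\subsection{Deleting a Constant Fraction of the Rows}

\begin{lemma}[One round]\label{lem:round}
Let $A$ have rank $r$ and $m$ nonzero rows, and suppose $M:=m/(2r^{p/2})$ exceeds a large constant. There are multipliers in $[0,2]$, at least $cm$ of them zero, that change every value $\|Ax\|_p^p$ by a relative amount at most $CM^{-1/2}\log^{-\zeta/2}(2+M/r)$.
\end{lemma}
\begin{proof}
Use Lemma~\ref{lem:lewis}. There are $N\ge m/2$ rows with $\nu_i\le2/m$. For these define $u_i:=(m\nu_i/2)^{1/p}v_i$. Jensen's inequality gives $F(x)\ge r^{-p/2}\|x\|^p$, so every $x$ with $(m/2)F(x)=M$ lies in the set $T$ of Eq.~\eqref{eq:T}. We will use the multipliers $1+z_i$ on these rows and one elsewhere. By homogeneity it suffices to find $z\in[-1,1]^N$ with $cN$ entries equal to $-1$ and
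\begin{equation}\label{eq:goal}
 \sup_{x\in T}|\ip z{|s|^p}|\le C\sqrt M\log^{-\zeta/2}(2+M/r).
\end{equation}
Let $\delta_0$ be as in Lemma~\ref{lem:color}. If $M/r$ is bounded by a constant, apply Theorem~\ref{thm:smooth} with $\delta:=\delta_0$, $\beta:=p-2$ and $\phi(t):=|t|^p/(p(p-1))$. Then apply Lemma~\ref{lem:color} on the resulting set $I$, and put $z:=0$ off $I$. From now on suppose $M/r$ is large.

\emph{An analytic part.} Let $k:=\lceil p\rceil$. By scaling, the second derivative of $|t|^p$ equals $c_p\int_0^\infty\sin^{2k}(yt)y^{1-p}\,dy$. For $q\ge1$ define $P(t)=\sum_{n\ge2}b_nt^n$ by
\[
 P''(t):=c_p\int_0^q\sin^{2k}(yt)y^{1-p}\,dy .
\]
Replacing $\sin$ by $\sinh$ shows that $\Gamma:=\sum_nn^2|b_n|\le e^{Cq}$. The remainder $R(t):=|t|^p-P(t)$ has $R(0)=R'(0)=0$ and
\[
 |R''(t)|\le C\min\{|t|,1/q\}^{p-2}\le Cq^{-\zeta/2}|t|^\beta,\qquad\beta:=p-2-\zeta/2>p/2-1 .
\]
By Theorem~\ref{thm:smooth}, the family $\{R(s):x\in T\}$ is $(\delta_0,Cq^{-\zeta/2}\sqrt M)$-tame on a set $I$ of at least $N/2$ rows. We restrict to $I$.

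\emph{Cancelling its leading directions.} We have $P(s)=\mathsf A\Phi(x)$, where $\mathsf A$ has rows $(|b_n|^{1/2}u_i^{\otimes n})_n$ and $\Phi(x):=(\sgn(b_n)|b_n|^{1/2}x^{\otimes n})_n$. The map $\Phi$ is $\sqrt\Gamma$-Lipschitz on the unit ball, and $\|\mathsf A\|_{\rm HS}^2\le\Gamma|I|$. Let $H$ be the orthogonal complement of the $\lfloor\delta_0|I|\rfloor$ leading left singular vectors of $\mathsf A$, and let $\Pi$ project onto $H$. Then $\|\Pi\mathsf A\|_{\rm op}^2\le\Gamma/\delta_0$, so Lemma~\ref{lem:gauss} gives $\E\sup_{x\in T}|\ip G{\Pi P(s)}|\le C\Gamma\sqrt r$.

Lemma~\ref{lem:color} now gives $z\in H$ with
\[
 |\ip z{|s|^p}|\le|\ip z{R(s)}|+|\ip z{\Pi P(s)}|\le Cq^{-\zeta/2}\sqrt M+C\Gamma\sqrt r\qquad(x\in T).
\]
Take $q:=c\log(M/r)$, with $c$ so small that $\Gamma\le(M/r)^{1/4}$. This proves Eq.~\eqref{eq:goal}.
\end{proof}

\subsection{From Tame Families to Colorings}

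The next lemma is a Gaussian form of Beck's pigeonhole argument~\cite{beck}.

\begin{lemma}[Coloring a tame family]\label{lem:color}
There is an absolute $\delta_0>0$ such that the following holds for large $n$. Let $\mathcal F\subseteq\R^n$ be $(\delta_0,b)$-tame, let $\E\sup_{f\in\mathcal F'}|\ip Gf|\le b'$, and let $H$ have codimension at most $\delta_0n$. Then some $z\in H\cap[-1,1]^n$ has $\Omega(n)$ entries equal to $-1$ and satisfies $|\ip zf|\le b$ on $\mathcal F$ and $|\ip zf|\le8b'$ on $\mathcal F'$.
\end{lemma}
\begin{proof}
With probability at least $1/2$, both $|B(G)|\le4\delta_0n$ and $\sup_{\mathcal F'}|\ip Gf|\le4b'$ hold. There are at most $e^{\delta_1n}$ sets of that size, where $\delta_1:=4\delta_0\log(e/(4\delta_0))$. Hence we can fix such a set $B$ and the coordinates of $G$ on $B$ so that, with conditional probability at least $e^{-\delta_1n}/2$, we have $B(G)=B$ and the supremum is at most $4b'$.

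Let $\mathcal K$ consist of the vectors that vanish on $B$ and obey the two required inequalities. For two conditionally independent copies, $(G-G')/\sqrt2$ is standard Gaussian on the coordinates outside $B$. It lies in $\mathcal K$ with probability at least $e^{-2\delta_1n}/4$. The Gaussian measure of the parallel sections of a symmetric convex set is an even log-concave function, so it is largest at the central section. Thus $\mathcal K\cap H$ has at least the same measure in a subspace of codimension at most $5\delta_0n$. For small $\delta_0$ apply Lemma~\ref{lem:rothvoss}, and change the sign of $z$ if needed.
\end{proof}

\section{Local Approximation of the Queries}\label{sec:local}

Fix $p>2$ and $0<\sigma\le1/2$. In this section and the next, a scale $h>0$ is \emph{small} if it lies below a constant depending on $p$ and $\sigma$. A word is \emph{$h$-short} if its cost is at most $h^{-2-\sigma}\log^C(1/h)$. For small $h$, its cost and its number of atoms are then at most $h^{-3}$.

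\subsection{Main Result}

The point of the following theorem is that the cost does not depend on $M$.

\begin{theorem}[Local approximation]\label{thm:local}
For every small $h$ there are a set $I_h$ that omits at most $hN/4$ rows, and a dictionary on $[N]$ whose regions have size at most $h^{-C}M$ and whose vectors have entries in $[-1,1]$, with the following property. Every $x\in T$ has an $h$-short word, with vector $\hat s$, and an exceptional set $E$ of at most $h^{20}M$ rows. Each $i\in I_h\setminus E$ lies in at most one region of the word and satisfies
\begin{equation}\label{eq:local}
 |\hat s_i-s_i|\le7h,\qquad \hat s_i=0\ \text{ if }|s_i|\le h .
\end{equation}
\end{theorem}
\begin{proof}
Take the blocks and the set $I_h$ from Lemma~\ref{lem:blocks} with $\tau:=h^{20}/3$. The blocks have size $m\in[\tau M,2M]$, and the numbers $D$ and $K$ of that lemma are at most $h^{-C}$. Define $\eta:=\tau/(24K)$.

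\emph{Step 1: probes.} For a block $b$ let $\Sigma_b:=m^{-1}\sum_{i\in b}u_iu_i^\top$. Let $\Pi_b$ project onto its eigenvectors with eigenvalue at least $(\eta h)^2$, so that $\Pi_b$ has rank at most $(\eta h)^{-2}$. Apply Lemma~\ref{lem:net} to the vectors $\Pi_bu_i$, $i\in b$, with threshold $2h$ and density $\eta^2$. It selects at most $h^{-C}$ of them, which we call the probes of $b$.

Suppose $\|y\|\le2$ and $|\ip vy|\le2h$ for every probe $v$ of $b$. Then $|\ip{\Pi_bu_i}y|\le2h$ for all but $\eta^2m$ rows of $b$. The mean of $\ip{(I-\Pi_b)u_i}y^2$ over $b$ is at most $4(\eta h)^2$. Therefore
\begin{equation}\label{eq:probe}
 |\{i\in b:|\ip{u_i}y|>3h\}|\le5\eta^2m .
\end{equation}
Each probe $v$ of $b$ satisfies $\ip vx^2\le(\eta h)^{-2}x^\top\Sigma_bx$. For $x\in T$, Jensen's inequality gives $\sum_b(x^\top\Sigma_bx)^{p/2}\le DM/m\le D/\tau$. Hence the sum of $|\ip vx|^p$ over the probes of all blocks is at most $h^{-C}$. Lemma~\ref{lem:poly_energy} gives a dictionary on the probes, and for each $x\in T$ an $h$-short word whose vector $f$ is within $h$ of all probe values.

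\emph{Step 2: returning to the rows.} An atom \emph{touches} $b$ if its region contains a probe of $b$. Replace its region by the union of the blocks it touches. Every row is in at most $D$ blocks, so Eq.~\eqref{eq:kraft} holds after adding $C\log(1/h)$ to each cost. Now cluster at threshold $h^6\tau M\le m$. This is the dictionary of the theorem. The words remain $h$-short, and the regions have size at most $h^{-C}M$. At most $\tau M$ rows lie in two clusters of a word.

All atoms of a word that touch $b$ belong to one cluster, which therefore determines $f$ on the probes of $b$. As a function of these values alone, choose $y_b$ in the unit ball whose probe values are within $h$ of them. Such a vector exists, since $x$ qualifies. Choose $y_b:=0$ if all the values vanish. Then Eq.~\eqref{eq:probe} applies to $y_b-x$.

Call $b$ \emph{heavy} if $|\ip{u_i}{y_b}|>4h$ for more than $\eta m$ of its rows. We define the vector of a cluster at a row $i$ as follows. Take the first heavy block $b\ni i$ that the cluster touches, in a fixed order of the blocks, and use $\ip{u_i}{y_b}$ if its modulus exceeds $4h$. In all other cases use zero.

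\emph{Step 3: exceptional rows.} Let $E$ consist of the following rows.
\begin{enumerate}
\item The rows in two clusters. There are at most $\tau M$.
\item The rows of $I_h$ with $|s_i|\ge h$ that lie outside the $K$ blocks given for $x$ by Lemma~\ref{lem:blocks}. There are at most $\tau M$.
\item The rows with $|s_i|>7h$ in those of the $K$ blocks that are not heavy. By Eq.~\eqref{eq:probe} there are at most $K(\eta+5\eta^2)m\le2K\eta m$.
\item The rows $i$ of a heavy block $b$ with $|\ip{u_i}{y_b}-s_i|>3h$. A heavy block has at least $\eta m/2$ rows with $|s_i|>h$, and such rows have at most $DMh^{-p}\le Km$ incidences with blocks. So there are at most $2K/\eta$ heavy blocks, and they contribute at most $10K\eta m$ rows.
\end{enumerate}
Thus $|E|\le3\tau M=h^{20}M$. Let $i\in I_h\setminus E$. If $i$ lies in a heavy block, then $\hat s_i$ is obtained by thresholding at $4h$ a number within $3h$ of $s_i$. Otherwise $\hat s_i=0$ and $|s_i|\le7h$. Both cases give Eq.~\eqref{eq:local}.
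\end{proof}

\subsection{Covering the Large Entries by Blocks}

\begin{lemma}[Blocks]\label{lem:blocks}
Let $0<h,\tau<1$ and $k:=2\lceil p/2\rceil$, and define $m:=\lceil\tau M\rceil$, $D:=\lceil8h^{-4k-1}/\tau\rceil$ and $K:=Dh^{-p}/\tau$. There are $m$-element subsets of $[N]$, called blocks, with each row in at most $D$ of them, and a set $I_h$ omitting at most $hN/4$ rows, such that the following holds. For each $x\in T$, at most $K$ blocks cover all but $\tau M$ rows of $\{i\in I_h:|s_i|\ge h\}$.
\end{lemma}
\begin{proof}
Take a maximal collection of $m$-element sets subject to three conditions. Each set $b$ has a witness $x_b\in T$ with $|\ip{u_i}{x_b}|\ge h$ for all $i\in b$. Two sets share at most $m/D$ rows. Each row lies in at most $D$ sets. Let $n$ be the number of sets, and let $I_h$ consist of the rows that lie in fewer than $D$ of them.

Let $Y$ be the $N\times n$ incidence matrix and let $Z_{ib}:=\ip{u_i}{x_b}^k=\ip{u_i^{\otimes k}}{x_b^{\otimes k}}$. Their Schatten norms satisfy
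\[
 \|Z\|_{S_1}^2\le Nn,\qquad\|Z\|_{S_2}^2\le nM,\qquad
 \|Y\|_{S_4}^4=\sum_{b,b'}|b\cap b'|^2\le nm^2+\frac mD\,nmD=2nm^2 .
\]
By H\"older's inequality,
\[
 (h^knm)^4\le\ip YZ^4\le\|Y\|_{S_4}^4\|Z\|_{S_{4/3}}^4\le\|Y\|_{S_4}^4\|Z\|_{S_1}^2\|Z\|_{S_2}^2\le2n^3m^2NM .
\]
Hence $nm\le2h^{-4k}N/\tau$, and $I_h$ omits at most $nm/D\le hN/4$ rows.

The set to be covered has at most $Mh^{-p}$ rows. As long as $m$ of them are uncovered, maximality gives a block that contains more than $m/D$ of those $m$ rows. After at most $K$ steps, at most $m-1\le\tau M$ rows remain.
\end{proof}

\subsection{Vectors of Polynomial Energy}

\begin{lemma}[Local approximation at polynomial energy]\label{lem:poly_energy}
Let $h$ be small, let $2\le L\le h^{-C}$, and let $v_j$, $j\in J$, have norm at most one. There is a dictionary on $J$, with regions of size at most $h^{-C'}$, such that every $x$ with $\|x\|\le1$ and $\sum_j|\ip{v_j}x|^p\le L$ has an $h$-short word whose vector is within $h$ of $(\ip{v_j}x)_j$ in each entry.
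\end{lemma}
\begin{proof}
Let $n:=\lceil2/\sigma\rceil$ and $h':=2^{-n-2}h$. Apply Lemma~\ref{lem:dk} at scale $h'/(n+3)$, so that its error is $h'$. Order the matrices so that $D_1\ge\cdots\ge D_n$, and put $D_{n+1}:=0$. We have $\sum_l\|z_l\|_1\le h^{-3}$.

Let $f_0:=0$, and obtain $f_l$ from $f_{l-1}+K_lz_l$ by erasing the entries of modulus at most $2^lh'$. Then $\|f_l-\sum_{l'\le l}K_{l'}z_{l'}\|_\infty\le(2^{l+1}-2)h'$, so $f_n$ has the required accuracy. If $f_l(j)\ne0$ and $(K_{l'}z_{l'})_j=0$ for all $l'>l$, then $|\ip{v_j}x|>2^lh'-(2^l-2)h'-h'=h'$. Hence
\begin{equation}\label{eq:support}
 |\supp f_l|\le L(h')^{-p}+h^{-3}D_{l+1}.
\end{equation}

Define $\kappa_l:=\log(2+D_l)+C_1\log(1/h)$ with $C_1$ large. Consider the integer multiples of the columns of $K_l$ with coefficient at most $h^{-3}$ in modulus. With their supports as regions and with cost $\kappa_l$, they form a dictionary. We show by induction that $f_l$ is the vector of a word whose regions partition $\supp f_l$, whose atoms each cost at least $\kappa_l$, and whose total cost is at most $4^l\sum_{l'\le l}\|z_{l'}\|_1\kappa_{l'}$.

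Unite the dictionary for $f_{l-1}$ with that of the columns of $K_l$. By Eq.~\eqref{eq:support}, all regions have size at most $e^{\kappa_l}$. Cluster at threshold one. The two operations add at most $2+\kappa_l$ per atom, so costs at most quadruple. The clusters of a word have disjoint regions, so the erasure acts on each of their vectors separately. Shrinking each region to the support of the resulting vector completes the induction.

The cost bound of Lemma~\ref{lem:dk} shows that the word for $f_n$ is $h$-short, and Eq.~\eqref{eq:support} bounds its regions.
\end{proof}

\section{Discrepancy of Smooth Functions of the Rows}\label{sec:smooth}

Define $h_j:=2^{-j}$, fix a large $j_0$, and let $I:=\bigcap_{j\ge j_0}I_{h_j}$. Then $|I|\ge N/2$. In this section all vectors and regions are restricted to $I$. We write $\hat s_j$ for the approximation of Theorem~\ref{thm:local} at scale $h_j$.

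A family of vectors indexed by $x\in T$ is \emph{$h$-local} if its members are the vectors of $h$-short words in one dictionary, whose regions have size at most $h^{-C}M$ and whose vectors have entries bounded by $h^{-C}$. This property survives decreasing $h$, adding two families, and clustering at a threshold $h^{C}M$. Each family below arises from Theorem~\ref{thm:local} through a bounded number of such operations, so the implicit constants do not depend on the scale or on $j_0$.

\subsection{Main Result}

\begin{theorem}[Smooth functions are tame]\label{thm:smooth}
Fix $p>2$, $\beta>p/2-1$ and $\delta>0$. Let $\phi\in C^2[-1,1]$ satisfy $\phi(0)=\phi'(0)=0$ and $|\phi''(t)|\le|t|^\beta$. In the setting of Eq.~\eqref{eq:T}, there is a set $I$ of at least $N/2$ rows on which $\{\phi(s(x)):x\in T\}$ is $(\delta,C_{p,\beta,\delta}\sqrt M)$-tame.
\end{theorem}
\begin{proof}
We may assume $\beta\le p/2$. Define $\gamma:=\beta+1-p/2\in(0,1]$ and $\sigma:=\gamma/52$. Choose $j_0$ so that $h_{j_0}$ is small and at most $\delta/2$. Let $V_\omega$ be the vectors in the word of $x$ at scale $h_j$, and define
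\[
 \Psi_j:=\sum_\omega\phi'(V_\omega),\qquad
 \Xi_j:=\sum_\omega\big(\phi(V_\omega)-V_\omega\phi'(V_\omega)\big).
\]
Both families are $h_j$-local. Off the exceptional set, $\Psi_j=\phi'(\hat s_j)$ and $\Xi_j+\Psi_js=\phi(\hat s_j)+\phi'(\hat s_j)(s-\hat s_j)$. We claim that
\begin{equation}\label{eq:taylor}
 \|\phi'(s)-\Psi_j\|\le Ch_j^\gamma\sqrt M,\qquad
 \|\phi(s)-\Xi_j-\Psi_js\|\le Ch_j^{1+\gamma}\sqrt M .
\end{equation}
At a nonexceptional row $i$, Eq.~\eqref{eq:local} shows that $\hat s_j$ differs from $s_i$ by at most $7\min\{h_j,|s_i|\}\le7h_j^\gamma|s_i|^{1-\gamma}$. Between the two values, $|\phi''|\le C|s_i|^\beta$. So the first error is at most $Ch_j^\gamma|s_i|^{p/2}$ at this row, and the second is at most $Ch_j^{1+\gamma}|s_i|^{p/2}$. On the exceptional set both errors have entries at most $Ch_j^{-3}$, hence norm at most $Ch_j^7\sqrt M$. This proves the claim.

Put $\Psi_{j_0-1}=\Xi_{j_0-1}:=0$. Since $\|\phi(s)\|,\|\phi'(s)\|\le\sqrt M$, Eq.~\eqref{eq:taylor} also holds for $j=j_0-1$ with a larger constant. Therefore, for a large constant $C_1$ and each $j\ge j_0$, the families $\alpha:=(\Xi_j-\Xi_{j-1})/C_1$ and $\psi:=(\Psi_j-\Psi_{j-1})/C_1$ satisfy the hypotheses of Lemma~\ref{lem:affine} with $\rho:=h_j^\gamma$. The increments $C_1(\alpha+\psi s)$ sum to $\phi(s)$. Their tameness parameters sum to $\sum_jh_j\le\delta$ and to $C\sum_jh_j^{\gamma-26\sigma}\sqrt M\le C\sqrt M$.
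\end{proof}

\subsection{Local Families}

\begin{lemma}[Local families are tame]\label{lem:scalar}
Let $h$ be small and $\varrho\ge h^2$. An $h$-local family of vectors of norm at most $\varrho\sqrt M$ is $(h^2,\varrho h^{-1-\sigma}\sqrt M)$-tame.
\end{lemma}
\begin{proof}
Cluster at threshold $h^{C}M$, with $C$ so large that the inner products between distinct clusters of a word have absolute sum at most $h^4M$. The new atoms of each word then satisfy $\sum_\omega\|V_\omega\|^2\le2\varrho^2M$. Call $\omega$ bad for $g$ if
\[
 |\ip g{V_\omega}|>2\|V_\omega\|\sqrt{\kappa_\omega+\log(2/h^2)} .
\]
This has probability at most $h^2e^{-\kappa_\omega}$. Let $B(g)$ be the union of the regions of the bad atoms. By Eq.~\eqref{eq:kraft}, $\E|B(G)|\le h^2|I|$.

If $g$ and $g'$ agree on $B(g)\cup B(g')$, an atom that is bad for either of them is orthogonal to $g-g'$. By Cauchy--Schwarz the other atoms of a word contribute at most $C\varrho\sqrt M\,h^{-1-\sigma/2}\log^C(1/h)$, which is within the stated bound for small $h$.
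\end{proof}

\subsection{Affine Increments}

\begin{lemma}[Affine increments are tame]\label{lem:affine}
Let $h=h_j$ with $j\ge j_0$, and let $h\le\rho\le1$. Let $\alpha$ and $\psi$ be $h$-local families, where the atoms for $\psi$ have entries in $[-1,1]$. Suppose that $\|\psi\|\le\rho\sqrt M$ and $\|\alpha+\psi s\|\le h\rho\sqrt M$ for every $x\in T$. Then the family $\alpha+\psi s$ is $(h,C\rho h^{-26\sigma}\sqrt M)$-tame.
\end{lemma}
\begin{proof}
Cluster the dictionary of $\psi$ at threshold $h^{56}M$. Then $\psi=\sum_{\omega\in W}\psi_\omega$ for an $h$-short word $W=W(x)$, and
\begin{equation}\label{eq:pieces}
 \|\psi_\omega\|_\infty\le h^{-3},\qquad\sum_{\omega\in W}\|\psi_\omega\|^2\le2\rho^2M,\qquad
 |R_\omega\cap R_{\omega'}|\le h^{50}M\quad(\omega\ne\omega'\in W).
\end{equation}
Every atom costs at most $h^{-3}$, so each row lies in at most $\exp(h^{-3})$ regions.

\emph{Step 1: a spectral split.} Define $\lambda:=h^{40}$ and $\Sigma_\omega:=M^{-1}\sum_i\psi_\omega(i)^2u_iu_i^\top$. Let $Q_\omega$ project onto the eigenvectors of $\Sigma_\omega$ with eigenvalue at most $\lambda$. Let $P_\omega$ be the orthogonal projection of $\R^I$ onto $\{\psi_\omega s(y):Q_\omega y=0\}$. Its rank is at most $2/\lambda$, and its range is supported in $R_\omega$. Since $\ip{\psi_\omega s(y)}{\psi_\omega s(y')}=My^\top\Sigma_\omega y'$, we have
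\[
 \psi s=U+F,\qquad U:=\sum_{\omega\in W}\psi_\omega s(Q_\omega x),\qquad F:=\sum_{\omega\in W}P_\omega(\psi_\omega s).
\]
Here $\|U\|\le h^{-3}\sqrt{\lambda M}\le h\rho\sqrt M$. By Lemma~\ref{lem:bulk}, $U$ is $(h^2,C\rho\sqrt M)$-tame.

If $f=\psi_\omega s(y)$ and $Q_\omega y=0$, then $\|f\|^2\ge\lambda M\|y\|^2$. Thus
\begin{equation}\label{eq:flat}
 \|f\|_\infty\le h^{-23}\|f\|/\sqrt M\qquad\text{for $f$ in the range of }P_\omega .
\end{equation}
By Eq.~\eqref{eq:pieces}, such vectors for distinct atoms of $W$ obey $|\ip{f_\omega}{f_{\omega'}}|\le h^4\|f_\omega\|\|f_{\omega'}\|$. As $|W|\le h^{-3}$, this gives
\begin{equation}\label{eq:orth}
 \Big\|\sum_{\omega\in W}f_\omega\Big\|^2\le2\sum_{\omega\in W}\|f_\omega\|^2 .
\end{equation}

\emph{Step 2: local approximations of $F$.} Let $j\le l\le26j$. Unite the dictionaries of $\psi$ and $\hat s_l$, and cluster at threshold $h_l^{20}M$. For $\omega\in W$ let $\hat s_l^{\,\omega}$ be the sum of the pieces of $\hat s_l$ in the cluster of $\omega$, and define
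\[
 F_l:=\sum_{\omega\in W}P_\omega(\psi_\omega\hat s_l^{\,\omega}),\qquad
 e_{\omega,l}:=P_\omega\big(\psi_\omega(s-\hat s_l^{\,\omega})\big).
\]
Each cluster determines its own part of $F_l$, and Eq.~\eqref{eq:flat} bounds the entries of that part by $h_l^{-C}$. So $F_l$ is $h_l$-local.

The piece $\psi_\omega$ meets each of the at most $h_l^{-3}$ omitted pieces of $\hat s_l$ in fewer than $h_l^{20}M$ rows. Moreover $|s-\hat s_l|\le7h_l$ outside $h_l^{20}M$ rows, on which it is at most $2h_l^{-3}$. Hence
\begin{equation}\label{eq:error}
 \|e_{\omega,l}\|\le7h_l\|\psi_\omega\|+3h_l^4\sqrt M .
\end{equation}
By Eq.~\eqref{eq:pieces} and Eq.~\eqref{eq:orth}, $\|F-F_l\|=\|\sum_\omega e_{\omega,l}\|\le Ch_l\rho\sqrt M$.

\emph{Step 3: a finite chain.} Write
\[
 \alpha+\psi s=U+(\alpha+F_j)+\sum_{l=j+1}^{26j}(F_l-F_{l-1})+\sum_{\omega\in W}e_{\omega,26j}.
\]
The family $\alpha+F_j=(\alpha+\psi s)-U-(F-F_j)$ is $h_j$-local with norm at most $Ch_j\rho\sqrt M$. The family $F_l-F_{l-1}$ is $h_l$-local with norm at most $Ch_l\rho\sqrt M$. By Lemma~\ref{lem:scalar}, the term at scale $h_l$ is $(h_l^2,C\rho h_l^{-\sigma}\sqrt M)$-tame for $j\le l\le26j$.

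For the last term, let $B(g)$ be the union of the regions with $\|P_\omega g\|>h^{-21}$. By the rank bound and Lemma~\ref{lem:gauss}, each of these events has probability at most $\exp(-h^{-4})$. Hence $\E|B(G)|\le h^2|I|$. If $g$ and $g'$ agree on $B(g)\cup B(g')$, then $\|P_\omega(g-g')\|\le2h^{-21}$ for every $\omega$. By Eq.~\eqref{eq:error}, the last term is therefore $(h^2,Ch^{-3-21+26}\sqrt M)$-tame. Adding all the parameters proves the lemma.
\end{proof}

\subsection{The Directions of Small Variance}

The triangle inequality over the atoms of $W$ would lose a factor $\sqrt{|W|}$. We avoid this loss by replacing the Gaussian vector of each atom with its projection onto a large dilate of $T$, and showing that these projections are nearly orthogonal.

\begin{lemma}[The part with small eigenvalues]\label{lem:bulk}
The family $U$ from Step~1 of the proof of Lemma~\ref{lem:affine} is $(h^2,C\rho\sqrt M)$-tame.
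\end{lemma}
\begin{proof}
Define
\[
 X_\omega(g):=M^{-1/2}\sum_ig_i\psi_\omega(i)Q_\omega u_i,\qquad\text{so that}\qquad
 \ip gU=\sqrt M\sum_{\omega\in W}\ip{X_\omega}x .
\]
For Gaussian $g$, the covariance of $X_\omega$ is $Q_\omega\Sigma_\omega Q_\omega$, which is at most $\lambda I$ and at most $\Sigma_\omega$. Its trace is at most $\rho_\omega^2:=\|\psi_\omega\|^2/M\le2$. Let $X_{\omega'}^\omega$ be the part of the sum defining $X_{\omega'}$ with $i\in R_\omega$. Define $\mu:=h^8$ and $n:=4h^{-19}$. For $1\le a\le n+1$ let $v_{\omega,a}$ be the point of $\mu^{-a}T$ nearest to $X_\omega$. Then $\|v_{\omega,a}\|\le\|X_\omega\|$, and $v_{\omega,a}$ depends only on the coordinates of $g$ in $R_\omega$. Call $\omega$ \emph{good} if
\begin{enumerate}
\item[(i)] $\|X_\omega\|\le\rho_\omega+\mu$, and in particular $\|X_\omega\|\le2$;
\item[(ii)] $\|X_{\omega'}^\omega\|\le\mu$ for every atom $\omega'$ with $|R_\omega\cap R_{\omega'}|\le h^{50}M$;
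\item[(iii)] $|\ip{X_{\omega'}-X_{\omega'}^\omega}{v_{\omega,a}}|\le\mu$ for every atom $\omega'$ and every $a\le n$.
\end{enumerate}
Let $B(g)$ be the union of the regions of the atoms that are not good.

\emph{The probability of failure.} By Lemma~\ref{lem:gauss}, (i) fails with probability at most $\exp(-h^{-24}/2)$. The same lemma shows that a centered Gaussian vector $Y$ with $\E\|Y\|^2=\xi^2\le4\lambda$ satisfies
\begin{equation}\label{eq:tail}
 \Pr[\|Y\|>\mu]\le C(\xi/\mu)^{k}\exp(-h^{-24}/32)\qquad(k\in\{2,p\}).
\end{equation}
The factor $\xi^k$ lets us sum over all atoms, however many there are.

In (ii), $\xi_{\omega'}^2\le h^{-6}|R_\omega\cap R_{\omega'}|/M\le\lambda$. The bound on the number of regions through a row gives $\sum_{\omega'}\xi_{\omega'}^2\le h^{-C}\exp(h^{-3})$.

For (iii), condition on the coordinates in $R_\omega$, assume (i), and put $v:=v_{\omega,a}$. The inner product is then centered Gaussian with variance $\xi_{\omega'}^2\le\min\{4\lambda,v^\top\Sigma_{\omega'}v\}$. By H\"older's inequality on each region, and since $v\in\mu^{-n}T$,
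\[
 \sum_{\omega'}\xi_{\omega'}^p\le\frac{h^{-C}}M\sum_{\omega'}\sum_{i\in R_{\omega'}}|\ip{u_i}v|^p\le h^{-C}\exp(h^{-3})\mu^{-pn}.
\]
Now sum Eq.~\eqref{eq:tail} over $\omega'$ and $a$. All prefactors are at most $\exp(h^{-20})$ for small $h$, so an atom fails to be good with probability at most $\exp(-h^{-4})$. Hence $\E|B(G)|\le h^2|I|$.

\emph{Good atoms.} Let $W'$ be any set of good atoms of $W$. If $v$ is the point of a symmetric convex set nearest to $X$, and $\|X\|\le2$, then every $y$ in that set satisfies $|\ip{X-v}y|\le\ip{X-v}v\le\|X\|^2/4\le1$. Thus, for $\omega\in W'$,
\begin{equation}\label{eq:normal}
 |\ip{X_\omega-v_{\omega,a}}y|\le\mu\qquad(y\in\mu^{1-a}T).
\end{equation}
The dilates are nested, so $\|v_{\omega,a+1}-v_{\omega,a}\|^2\le\|X_\omega-v_{\omega,a}\|^2-\|X_\omega-v_{\omega,a+1}\|^2$. Summing over $a\le n$ and $\omega\in W'$ gives at most $4h^{-3}=n\mu^2$. Hence for some $a\le n$ we have $\|v_{\omega,a+1}-v_{\omega,a}\|\le\mu$ for all $\omega\in W'$. For distinct $\omega,\omega'\in W'$,
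\begin{align*}
 |\ip{v_{\omega',a}}{v_{\omega,a}}|
 &\le|\ip{v_{\omega',a}-v_{\omega',a+1}}{v_{\omega,a}}|+|\ip{v_{\omega',a+1}-X_{\omega'}}{v_{\omega,a}}|+|\ip{X_{\omega'}}{v_{\omega,a}}|\\
 &\le2\mu+\mu+3\mu ,
\end{align*}
by the choice of $a$, by Eq.~\eqref{eq:normal}, and by (ii) and (iii), respectively. Consequently
\[
 \Big\|\sum_{\omega\in W'}v_{\omega,a}\Big\|^2\le\sum_{\omega\in W'}(\rho_\omega+\mu)^2+6h^{-6}\mu\le C\rho^2 .
\]
Applying Eq.~\eqref{eq:normal} to $y=x$ gives $|\sum_{\omega\in W'}\ip{X_\omega}x|\le C\rho+h^{-3}\mu\le C'\rho$.

Finally, suppose $g$ and $g'$ agree on $B(g)\cup B(g')$. Then $X_\omega(g)=X_\omega(g')$ unless $\omega$ is good for both. Apply the last bound to $g$ and to $g'$, with $W'$ the set of atoms of $W$ that are good for both.
\end{proof}

\section{Row Lower Bound for $p>2$}\label{sec:lower}

\subsection{Main Result}

\begin{theorem}[Lower bound above two]\label{thm:lower}
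For every $p>2$, $S_p(r,\epsilon)\ge c_pr^{p/2}\min\{\epsilon^{-2},r\}$.
\end{theorem}
\begin{proof}
For bounded $r$ the claim is trivial. For $\epsilon$ bounded below it is the classical bound $S_p(r,1/2)=\Omega_p(r^{p/2})$~\cite{bdgjn}. So let $r$ be large and $\epsilon$ small. Define $k:=\lfloor c_1\min\{\epsilon^{-2},r\}\rfloor\ge1$, where $c_1\le1/2$ is chosen below, and put $q:=\lceil r^{p/2}\rceil$ and $n:=qk$.

\emph{Rows and queries.} Let $e_0,\ldots,e_k\in\R^r$ be orthonormal, and let $O_1,\ldots,O_q$ be independent Haar orthogonal matrices. Let $\xi\in\{-1,1\}^{q\times k}$ be uniform and independent of them. Define
\[
 a_{g,l}:=O_g(e_0+e_l),\qquad x_g^\pm:=O_g\Big(e_0\pm k^{-1/2}\sum_{l=1}^k\xi_{g,l}e_l\Big)\qquad(g\in[q],\ l\in[k]).
\]
Write $f(x):=(|\ip{a_{g,l}}x|^p)_{g,l}\in\R^n$, and define
\[
 Z(\xi):=\sum_g(f(x_g^+)-f(x_g^-)),\qquad \mathcal E(\xi):=\sum_g(\|f(x_g^+)\|_1+\|f(x_g^-)\|_1).
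\]
The queries of group $g$ contribute $d\xi_{g,l}$ to the entry $(g,l)$ of $Z(\xi)$, where $d:=(1+k^{-1/2})^p-(1-k^{-1/2})^p\ge k^{-1/2}$. Write $Z(\xi)=d\xi+Y$.

For $g'\ne g$, the variable $\ip{a_{g,l}}{x_{g'}^\pm}$ is distributed as twice a coordinate of a uniform unit vector. Its absolute moments of orders $p$ and $2p$ are at most $Cr^{-p/2}$ and $Cr^{-p}$. Given the rotations, the contributions of the different $g'$ to $Y$ are independent, and each is odd in its own signs. Therefore
\[
 \E\|Y\|^2\le Cnqr^{-p}\le Cr^{1-p/2}d^2n,\qquad \E\,\mathcal E(\xi)\le Cq(k+nr^{-p/2})\le Cn .
\]
Call $\xi$ good if $\|Y\|\le d\sqrt n/2$ and $\mathcal E(\xi)\le C_2n$, where $C_2$ is large and independent of $c_1$. Since $p>2$ and $r$ is large, we can fix rotations for which the rows span $\R^r$ and at least half of the sign vectors are good. Each good $\xi$ satisfies
\begin{equation}\label{eq:test}
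 \ip\xi{Z(\xi)}\ge dn/2,\qquad\|Z(\xi)\|\le2d\sqrt n .
\end{equation}

\emph{Counting sparse weight vectors.} Define the seminorm $\|y\|_*:=\max_{\xi\text{ good}}|\ip y{Z(\xi)}|$. Let $A_\xi$ have the rows $(2+\xi_{g,l})^{1/p}a_{g,l}^\top$. Suppose that for each good $\xi$ the matrix $A_\xi$ has a sparsifier $w$ of size at most $m:=\lfloor c_0n\rfloor$, and put $y_\xi:=w\,(2+\xi)$. Then $|\ip{y_\xi-(2+\xi)}{f(x)}|\le3\epsilon\|f(x)\|_1$ for all $x$. With $c_1:=(48C_2)^{-2}$ this gives
\[
 \|y_\xi-(2+\xi)\|_*\le3C_2\epsilon n\le dn/16,\qquad\|y_\xi\|_*\le7dn .
\]
In each coordinate subspace of dimension $m$, the ball of radius $7dn$ is covered by $225^m$ balls of radius $dn/16$. So the good sign vectors fall into at most $\binom nm225^m$ classes of diameter at most $dn/4$.

Fix $\xi$ in a class. By Eq.~\eqref{eq:test}, every $\xi'$ in that class has $\ip{\xi'}{Z(\xi)}\ge dn/4$. By Hoeffding's inequality the class has probability at most $e^{-n/128}$. Hence $1/2\le\binom nm225^me^{-n/128}$, which is false for a small absolute $c_0$ and large $n$. Thus some $A_\xi$ needs more than $c_0n$ rows.
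\end{proof}

\appendix
\section{The Sparse Approximation Lemma}\label{app:dk}

The following argument is due to Dai and Kosov~\cite{dk}. We include it for completeness.

\begin{proof}[Proof of Lemma~\ref{lem:dk}]
Define $R:=\lceil h^{-2/n}\rceil$, $Q:=R^n\ge h^{-2}$, $d_l:=R^{n-l}$ and $\lambda:=h^p/L$. For $0\le a<2Q$ define $q_a\in[p,2p)$ by $1/q_a:=1/p-a/(4pQ)$.

\emph{Regularized vectors.} Given a linear order on $J$, let $w_{ja}$ minimize
\[
 \tfrac12\|w-v_j\|^2+\frac\lambda{q_a}\sum_{k\succeq j}|\ip{v_k}w|^{q_a},
\]
and let $m_{ja}\in[0,1/2]$ be the minimum. Choose the order that minimizes $\sum_{j,a}m_{ja}$. Stationarity reads
\begin{equation}\label{eq:stat}
 v_j-w_{ja}=\lambda\sum_{k\succeq j}|\ip{v_k}{w_{ja}}|^{q_a-2}\ip{v_k}{w_{ja}}v_k .
\end{equation}
Pairing with $w_{ja}$ gives $\|w_{ja}\|\le1$ and $\lambda\sum_{k\succeq j}|\ip{v_k}{w_{ja}}|^{q_a}\le1$. Pairing with $x$ and using H\"older's inequality gives $|\ip{v_j-w_{ja}}x|\le(\lambda L)^{1/p}=h$.

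\emph{Few pairs interact.} Let $E_{jk}:=\sum_a(\lambda/q_a)|\ip{v_k}{w_{ja}}|^{q_a}$ for $k\succeq j$, and $E_{jk}:=0$ otherwise. The row sums are at most $Q$. Moving $k$ to the front of the order raises $\sum_am_{ka}$ by at most $Q$, lowers $\sum_am_{ja}$ by at least $E_{jk}$ for $j\prec k$, and changes nothing else. So the column sums are at most $2Q$.

Define $t_l:=(h^2/12)^{4pR^l}$ and $\tau_l:=\lambda t_l/(2p)$. Call a pair $j\preceq k$ \emph{$l$-near} if $E_{jk}>\tau_l$, or if $\min\{E_{ji},E_{ki}\}>\tau_l$ for some $i$. Each index is the first or the second member of at most $D_l:=2Q/\tau_l+(2Q/\tau_l)^2$ such pairs, and $\log(2+D_l)\le CR^l\log(2L/h)$.

Suppose $j\preceq k$ is not $l$-near and $a-a'\ge d_l$. For $i\succeq k$ put $y_i:=|\ip{v_i}{w_{ja'}}|^{q_{a'}}$ and $y_i':=|\ip{v_i}{w_{ka}}|^{q_a}$. Then $y_k\le t_l$ and $\min\{y_i,y_i'\}\le t_l$. By Eq.~\eqref{eq:stat},
\begin{equation}\label{eq:far}
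\begin{aligned}
 |\ip{w_{ka}}{w_{ja'}}|&\le y_k^{1/q_{a'}}+\lambda\sum_iy_i^{1/q_{a'}}(y_i')^{1-1/q_a}\\
 &\le t_l^{1/q_{a'}-1/q_a}\Big(1+\lambda\sum_i(y_i+y_i')\Big)\le h^2/4 .
\end{aligned}
\end{equation}

\emph{Greedy approximation.} On the unit ball the objective decreases with $a$. Strong convexity therefore gives $\|w_{ja}-w_{ja'}\|^2\le2(m_{ja}-m_{ja'})$ for $a<a'$. Equip $Q$-tuples of vectors with the averaged inner product, and let $W_j^d:=(w_{j,a-d})_{Q\le a<2Q}$. Telescoping gives $\|W_j^d-W_j^{d'}\|^2\le|d-d'|/Q$. Define $U_{j1}:=W_j^{d_1}$ and $U_{jl}:=W_j^{d_l}-W_j^{d_{l-1}}$ for $2\le l\le n$. Then $\|U_{jl}\|^2\le R^{1-l}$ and $\|W_j^0-\sum_lU_{jl}\|\le h$. Let $(K_l)_{kj}:=hR^{l-1}\ip{W_k^0}{U_{jl}}$ if $j\preceq k$ is $l$-near, and let all other entries be zero.

Start from $X:=(x,\ldots,x)$, $Y:=0$ and $z_l:=0$, and visit the indices $k$ in order. While $|\ip{W_k^0}{X-Y}|>(n+1)h$, some $l$ has $|\ip{U_{kl}}{X-Y}|>h$. With the sign of this inner product, add $\pm hR^{l-1}U_{kl}$ to $Y$ and $\pm1$ to $z_l(k)$. This lowers $\|X-Y\|^2\le1$ by at least $h^2R^{l-1}$. Hence $\sum_lR^{l-1}\|z_l\|_1\le h^{-2}$, which gives the cost bound.

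When we leave $k$, we have $Y=\sum_l\sum_{j\preceq k}hR^{l-1}z_l(j)U_{jl}$ and $|\ip{v_k}x-\ip{W_k^0}Y|\le(n+2)h$. By Eq.~\eqref{eq:far}, $\ip{W_k^0}Y$ differs from $\sum_l(K_lz_l)_k$ by at most $\sum_lhR^{l-1}\|z_l\|_1h^2/2\le h/2$.
\end{proof}

\end{document}
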